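\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[$K$-theory of $p$-adic groups with Noetherian coefficients]
{The algebraic $K$-theory of reductive $p$-adic groups with Noetherian coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\COP}{\mathcal{C}\mathrm{op}}
\newcommand{\EG}{E_{\COP}(G)}
\newcommand{\modR}{\mathrm{mod}(R)}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IF}{\mathbb{F}}
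\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\Lbar}{\overline{\mathcal{L}}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfKH}{\mathbf{KH}}
\newcommand{\Ybr}[1]{Y\langle #1\rangle}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
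\makeatletter\let\c@equation=\c@theorem\makeatother

\begin{document}

\begin{abstract}
Let $G$ be a closed subgroup of a reductive $p$-adic group. We show that the $K$-theory of the derived category generated by compactly induced representations of $G$ is assembled from the compact open subgroups. This holds over every Noetherian ring, including $\IZ$ and fields of characteristic $p$. It implies the Farrell-Jones Conjecture for the Hecke algebra of $G$ over all regular $\IQ$-algebras. For connected reductive $G$ we determine exactly the commutative regular rings for which the assembly map of the Hecke algebra is bijective. In homotopy $K$-theory it is always bijective. The main tool is the rank filtration of a completion of the poset of lattices.
\end{abstract}

\maketitle

\section{Introduction}

Our results are collected in the following theorem. The notation is explained right after it.

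\begin{theorem}[Main Theorem]\label{main}
Let $G$ be a td-group with a proper continuous homomorphism
$\rho\colon G\to \GL_{n_1}(F_1)\times\dots\times\GL_{n_r}(F_r)$, where the $F_j$ are non-Archimedean local fields. Let $R$ be a ring. In \ref{main:K}, \ref{main:sharp} and \ref{main:KH} assume that the Hecke algebra $\calh(G;R)$ is defined.
\begin{enumerate}
\item\label{main:G} If $R$ is Noetherian, then the assembly map
\[
H_n^G(\EG;\bfK'_R)\to K'_n(G;R)
\]
is bijective for all $n\in\IZ$. There is a first quadrant spectral sequence
\[
E^2_{a,b}=S\!H^{G,\cali}_a\bigl(\EG;K'_b(?;R)\bigr)\implies K'_{a+b}(G;R),
\]
the map $\colim_{U\in\Sub_\cali(G)}K'_0(U;R)\to K'_0(G;R)$ is bijective, and $K'_n(G;R)=0$ for $n\le-1$;

\item\label{main:K} If $R$ is regular and Condition (Cent) holds, then the assembly map
\begin{equation}\label{assembly}
H_n^G(\EG;\bfK_R)\to K_n(\calh(G;R))
\end{equation}
is bijective for all $n\in\IZ$. If $R$ is regular and the orders of all finite subgroups of $G$ are invertible in $R$, for instance if $\IQ\subseteq R$, then $\bfK_R\simeq\bfK'_R$, so that all of \ref{main:G} holds for the groups $K_n(\calh(-;R))$;

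\item\label{main:sharp} If $G$ is a connected reductive $p$-adic group, $R$ is commutative, and Condition (Cent) fails, then \eqref{assembly} is not surjective for $n=2$;

\item\label{main:KH} The assembly map in homotopy $K$-theory
\[
H_n^G(\EG;\bfKH_R)\to K\!H_n(\calh(G;R))
\]
is bijective for all $n\in\IZ$.
\end{enumerate}
\end{theorem}

\begin{condition}[Cent]
If $\ell$ is a prime which is not invertible in $R$, then every element of order $\ell$ in $G$ has a compact centralizer.
\end{condition}

So for a connected reductive $p$-adic group and a commutative regular $\IZ[1/p]$-algebra, the map \eqref{assembly} is bijective in all degrees if and only if (Cent) holds.

By a \emph{td-space} we mean a second countable, locally compact, totally disconnected Hausdorff space, and by a \emph{td-group} a topological group on such a space. A homomorphism $\rho$ as above exists if $G$ is, modulo a compact normal subgroup, a closed subgroup of a reductive $p$-adic group. Local fields may have any characteristic. Rings $R$ are unital but need not be commutative. A ring is \emph{regular} if it is left Noetherian and each finitely generated module has finite projective dimension. It is \emph{uniformly regular} if in addition these dimensions are bounded.

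We fix a classifying space $\EG$ for the family $\COP$ of compact open subgroups and write $\cali$ for its set of isotropy groups. The subgroup category $\Sub_\cali(G)$ and the variant $S\!H$ of Bredon homology are those of \cite[Section~2]{recipes}.

Let $R$ be Noetherian and $H\subseteq G$ be an open subgroup. In the bounded derived category of smooth $H$-representations over $R$, take the thick subcategory generated by the compactly induced representations $\ind_U^HA$, where $U$ is compact open and $A$ is finitely generated over $R$. We denote its non-connective $K$-groups by $K'_n(H;R)$. They are the homotopy groups of $\bfK'_R(G/H)$ for a functor $\bfK'_R$ defined in Section~\ref{sec:categories}. If $G$ is connected reductive and $R$ is a commutative Noetherian $\IZ[1/p]$-algebra, then $K'_n(G;R)$ is Quillen's $K$-theory of the abelian category of finitely generated smooth representations, see Example~\ref{ex:fg}.

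Let $\calu_0$ be the set of compact open subgroups $U$ such that the index of every open subgroup of $U$ is invertible in $R$. We say that $\calh(G;R)$ \emph{is defined} if $\calu_0\neq\emptyset$. Then $G$ has a Haar measure with values in $R$, and $\calh(G;R)$ is the convolution algebra of compactly supported locally constant functions $G\to R$. For closed subgroups of reductive $p$-adic groups it suffices that $p$ is invertible in $R$. The functors $\bfK_R$ and $\bfKH_R$ are recalled in Subsection~\ref{subsec:Hecke}.

Bartels and L\"uck prove in \cite[Corollary~1.8]{BL} that \eqref{assembly} is bijective if $R$ is uniformly regular and $\IQ\subseteq R$, and derive the spectral sequence and the statements in degrees $\le 0$ in \cite[Theorem~1.1]{recipes}. In a footnote to that corollary they suggest that regularity should suffice. T\"onies \cite{Toenies} confirmed this in rank one. L\"uck \cite[Section~1.5]{Lueck-char} treats uniformly regular rings with $\calu_0=\COP$. He also shows that \eqref{assembly} is bijective after inverting $N$ if $N\cdot 1_R=0$. Assertion~\ref{main:K} removes uniformity in all ranks and weakens the condition on the primes to (Cent). Assertion~\ref{main:KH} contains the second result of L\"uck, since $K[1/N]$ and $K\!H[1/N]$ agree on $\IZ/N$-algebras \cite{Weibel-KH}. Assertion~\ref{main:G} needs neither regularity nor a Haar measure, and thus covers mod $p$ representations. It is an analogue of Moody's induction theorem for virtually polycyclic groups \cite{Moody}.

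Our proof does not use the main result of \cite{BL}, the geodesic flow, or controlled topology. It combines localization and d\'evissage, as Waldhausen \cite{Waldhausen} and T\"onies do for trees. To reach higher rank we complete the poset of lattices by adding the modules of smaller rank. Sheaves on the product of this space with its dual have a semiorthogonal decomposition by volume, and for each piece the assembly map is an equivalence. They are also filtered by rank. The stratum of rank zero gives the category we want to understand, and the other strata are handled by induction. Modules of smaller rank were used by Werner \cite{Werner} to compactify the building. Related ideas occur in Bezrukavnikov's work on sheaves on the building \cite{Bez} and, for $C^*$-algebras of semilattices, in \cite{CEL}.

The argument depends on $\rho$. It does not settle the conjecture for all td-groups, and it says nothing about the Kac-Moody groups of \cite{BLW}.

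\setcounter{tocdepth}{1}
\tableofcontents

\section{Smooth $G$-categories and their assembly maps}\label{sec:categories}

In this section $G$ is any td-group. A $G$-set is \emph{smooth} if its isotropy groups are open. Derived categories are regarded as $\IZ$-linear stable $\infty$-categories, and $\hom^*$ denotes graded morphism groups.

\subsection{Smooth $G$-categories}

Let $\cala$ be an essentially small abelian category with an action of the abstract group $G$. A \emph{germ} on an object $A$ is a $U$-equivariant structure $(uA\cong A)_{u\in U}$ for some $U\in\COP$. Two such structures define the same germ if they agree on an open subgroup.

\begin{definition}
We call $\cala$ a \emph{smooth $G$-category} if every object is equipped with a germ, such that each morphism is equivariant for some open subgroup and the germ of $gA$ is the translate of the germ of $A$. A \emph{$G$-functor} is an exact equivariant functor which preserves germs.
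\end{definition}

The basic example is the category $\modR$ of finitely generated modules over a Noetherian ring, with trivial action and trivial germs.

For $U\in\COP$ let $\cala^U$ be the abelian category of $U$-equivariant objects of $\cala$ whose structure represents the given germ. For a smooth $G$-set $S$ let $\Rep(S;\cala)$ be the category of $G$-equivariant families $(M_s)_{s\in S}$ in the ind-completion $\Ind(\cala)$ such that each morphism $A\to M_s$ with $A\in\cala$ is equivariant for some open subgroup. This condition passes to subobjects, quotients and direct sums, so $\Rep(S;\cala)$ is abelian. For example, $\Rep(G/H;\modR)$ is the category of smooth $H$-representations over $R$.

A $G$-map $S\to S'$ induces an exact functor $\Rep(S;\cala)\to\Rep(S';\cala)$ by summation over the fibers. Its right adjoint is the pullback, which is exact as well. For $s\in S$ and a compact open subgroup $U\subseteq G_s$ we write $\ind_{s,U}$ for the functor induced by $G/U\to S$, $gU\mapsto gs$.

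\begin{lemma}\label{lem:compact}
For $U\in\COP$ we have $\Rep(G/U;\cala)=\Ind(\cala^U)$. The functor $D^b(\cala^U)\to D^b(\Rep(G/U;\cala))$ is fully faithful, and for $A\in D^b(\cala^U)$ the functor $\hom^*(A,-)$ commutes with filtered colimits in $\Rep(G/U;\cala)$.
\end{lemma}

\begin{proof}
By definition every object of $\Rep(G/U;\cala)$ is a quotient of a sum of objects $\ind_{U'}^UA\in\cala^U$, with $U'\subseteq U$ open and $A\in\cala^{U'}$. For $A\in\cala^U$ the morphisms $A\to M$ are the invariants of the discrete $U$-module $\hom_{\Ind(\cala)}(A,M)$. As $U$ is profinite, they commute with filtered colimits in $M$. Since $\cala^U$ is closed under kernels and cokernels, the first claim follows. The other claims hold for the ind-completion of any abelian category \cite[Section~15.3]{KS}.
\end{proof}

\subsection{The Mackey formula}

A \emph{family} is a non-empty subset $\calu\subseteq\COP$ which is closed under conjugation and under passing to open subgroups. Let
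\[
\cald_\calu(S;\cala)\subseteq D^b(\Rep(S;\cala))
\]
be the thick subcategory generated by the objects $\ind_{s,U}A$ with $U\in\calu$, $U\subseteq G_s$ and $A\in\cala^U$. It is functorial in $S$ and $\cala$. We omit $\calu$ if $\calu=\COP$, and we write $R$ in place of $\modR$. Lemma~\ref{lem:compact} gives $\cald_\calu(G/U;\cala)=D^b(\cala^U)$ for $U\in\calu$. With $\bfK$ denoting non-connective $K$-theory, we put
\[
\bfK'_R(S)=\bfK(\cald(S;R)).
\]

Consider two generators $\ind_{s,U}A$ and $\ind_{s',U'}A'$. The pullback of the second along $G/U\to S$ is $\bigoplus_gA'_g$, where
\[
g\in U\backslash\{g\in G\mid gs'=s\}/U'\qquad\text{and}\qquad A'_g=\ind_{U\cap gU'g^{-1}}^U(gA')\in\cala^U.
\]

\begin{lemma}[Mackey formula]\label{lem:Mackey}
Let $\calb\subseteq\cala$ be a $G$-invariant Serre subcategory, possibly zero, and let $\calu$ be a family. Let $\caln(S)\subseteq\cald(S;\cala)$ be the thick subcategory generated by the image of $\cald_\calu(S;\calb)$, and put $\calq(S)=\cald(S;\cala)/\caln(S)$. Then the canonical map
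\[
\bigoplus_g\hom^*_{\calq(G/U)}(A,A'_g)\to\hom^*_{\calq(S)}(\ind_{s,U}A,\ind_{s',U'}A')
\]
is bijective.
\end{lemma}

\begin{proof}
For $\calb=0$ this follows from the adjunction and Lemma~\ref{lem:compact}, even for $A\in D^b(\cala^U)$. In general consider the homological functor
\[
h(M)=\colim_{A_1\to A}\hom^*_{\cald(S;\cala)}(\ind_{s,U}A_1,M),
\]
where $A_1\to A$ runs through the morphisms in $D^b(\cala^U)$ with cone in $\caln(G/U)$. By the first case $h(\ind_{s',U'}A')$ is the source of the map in question. In particular $h$ vanishes on the generators of $\caln(S)$, hence on $\caln(S)$. So $h(M)$ does not change if we also take the colimit over all $M\to M_1$ with cone in $\caln(S)$. Taking this colimit first, we get
\[
h(M)=\colim_{A_1\to A}\hom^*_{\calq(S)}(\ind_{s,U}A_1,M)=\hom^*_{\calq(S)}(\ind_{s,U}A,M).\qedhere
\]
\end{proof}

Let $B$ be $\IZ[z]$ or $\IZ[z^{\pm1}]$. Tensor products of stable categories are taken over $\IZ$ and are idempotent completed.

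\begin{lemma}\label{lem:poly}
The category $\cald_\calu(S;\cala)\otimes B$ is the thick subcategory generated by the objects $M\otimes B$, for $M\in\cald_\calu(S;\cala)$, in the bounded derived category of $B$-modules in $\Rep(S;\cala)$. For Noetherian $R$ we have $\cald(S;R)\otimes\IZ[z^{\pm1}]\simeq\cald(S;R[z^{\pm1}])$, naturally in $S$.
\end{lemma}

\begin{proof}
For generators $M$ and $M'$, Lemma~\ref{lem:compact} and adjunction show that the graded group of $B$-linear morphisms $M\otimes B\to M'\otimes B$ is $\hom^*(M,M')\otimes B$. This is the first claim.

For the second, let $A$ be a smooth $U$-representation which is finitely generated over $R[z^{\pm1}]$. It is the directed union of $U$-invariant finitely generated $R$-submodules $A_j$. Hence it is the colimit of the cokernels of the injective maps
\[
z\otimes1-1\otimes z\colon A_j\otimes\IZ[z^{\pm1}]\to(A_j+zA_j)\otimes\IZ[z^{\pm1}].
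\]
Being finitely presented, $A$ is a retract of one of these cokernels. So $\ind_{s,U}A$ lies in the thick subcategory above.
\end{proof}

\subsection{The cofiber of the assembly map}

Let $\bfF$ be a functor from smooth $G$-sets to spectra which takes disjoint unions to wedges. It defines a smooth $G$-homology theory \cite{DL}. Let $\Wh(\bfF)$ be the cofiber of the map of spectra which induces $H_*^G(\EG;\bfF)\to\pi_*\bfF(G/G)$. The construction $\Wh$ commutes with homotopy colimits.

\begin{lemma}\label{lem:retract}
Let $Z$ be a smooth $G$-set with compact isotropy groups. If $\bfF$ is a natural retract of $\bfF(-\times Z)$, then $\Wh(\bfF)\simeq0$.
\end{lemma}

\begin{proof}
The assembly map for $\bfF(-\times Z)$ is induced in $\bfF$-homology by the projection $\EG\times Z\to Z$, which is a $G$-homotopy equivalence.
\end{proof}

By an \emph{invariant} we mean a functor $\bfE$ from small $\IZ$-linear stable $\infty$-categories to spectra which preserves filtered colimits, inverts idempotent completions, and takes Verdier sequences to cofiber sequences. We need $\bfK$, see \cite{BGT}, and $\bfKH(-\otimes R)=|\bfK(-\otimes R[\Delta^\bullet])|$. The latter is \emph{homotopy invariant}, that is, it inverts the functors $\calc\to\calc\otimes\IZ[z]$. Once $\bfE$ and $\calu$ are fixed, we abbreviate
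\[
\Wh(\cala)=\Wh\bigl(\bfE(\cald_\calu(-;\cala))\bigr).
\]

A sequence of exact functors $\calb\to\cala\xrightarrow{q}\calc$ of abelian categories is called \emph{exact} if it identifies $\calb$ with a Serre subcategory and $\calc$ with $\cala/\calb$, and if the following holds.
\begin{itemize}
\item[(AR)] For each monomorphism $B\to A$ with $B\in\calb$ there is a morphism $A\to B'$ with $B'\in\calb$ such that the composite $B\to B'$ is a monomorphism.
\end{itemize}
This notion makes no reference to $G$, and it is stable under filtered colimits.

\begin{lemma}\label{lem:exact}
\begin{enumerate}
\item\label{lem:exact:seq} An exact sequence of $G$-functors $\calb\to\cala\xrightarrow{q}\calc$ induces a cofiber sequence $\Wh(\calb)\to\Wh(\cala)\to\Wh(\calc)$;
\item\label{lem:exact:colim} If $\cala$ is the colimit of a sequence of $G$-functors $\cala_0\to\cala_1\to\cdots$, then $\cald_\calu(S;\cala)=\colim_m\cald_\calu(S;\cala_m)$.
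\end{enumerate}
\end{lemma}

\begin{proof}
\ref{lem:exact:seq} We first show that $\calb^U\to\cala^U\to\calc^U$ is exact for $U\in\COP$. Let $A\in\cala^U$. A $U$-invariant subobject of $qA$ has the form $qA_1$ for a subobject $A_1\subseteq A$ in $\cala$. The inclusion of $A_1$ is equivariant for an open subgroup, so $A_1$ has finitely many $U$-translates. Replacing $A_1$ by their sum makes it $U$-invariant without changing $qA_1$. Applying this to graphs of morphisms shows that the faithful functor $\cala^U/\calb^U\to\calc^U$ is full. Each object of $\calc^U$ is a quotient of some $q(\ind_{U'}^UA')$, and by lifting the kernel we see that the functor is essentially surjective. A morphism $A\to B'$ as in (AR) is equivariant for some open $U'\subseteq U$. Since $\ind_{U'}^U$ is also right adjoint to restriction, it gives a morphism $A\to\ind_{U'}^UB'$ which verifies (AR) in $\cala^U$.

By (AR) the functor $D^b(\calb^U)\to D^b(\cala^U)$ is fully faithful \cite[Section~12]{Keller}. Its Verdier quotient is $D^b(\calc^U)$ by \cite[Theorem~3.2]{Miyachi}. Lemma~\ref{lem:Mackey} now shows that the functors $\cald_\calu(S;\calb)\to\cald_\calu(S;\cala)$ and $\cald_\calu(S;\cala)/\cald_\calu(S;\calb)\to\cald_\calu(S;\calc)$ are fully faithful. The image of the second contains all generators. It remains to apply $\bfE$ and $\Wh$.

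\ref{lem:exact:colim} The functor $\colim_m\cala_m^U\to\cala^U$ is fully faithful, because invariants of discrete $U$-modules commute with filtered colimits. Every object of $\cala^U$ is the cokernel of a morphism between objects $\ind_{U'}^UA$, where we may take $U'$ so small that $A$ comes from some $\cala_m^{U'}$. So the functor is an equivalence. As $D^b$ commutes with filtered colimits along exact functors, the claim follows from Lemma~\ref{lem:Mackey}.
\end{proof}

\subsection{Comparison with Hecke algebras}\label{subsec:Hecke}

Suppose that $\calh(G;R)$ is defined. Then $\calu_0$ is a family, and each $U\in\calu_0$ gives an idempotent $e_U\in\calh(G;R)$. Let $\calh_R(S)$ be the following $\IZ$-linear category. Its objects are the pairs $(s,U)$ with $s\in S$, $U\in\calu_0$ and $U\subseteq G_s$. A morphism $(s,U)\to(s',U')$ is an element of $e_{U'}\calh(G;R)e_U$ with support in $\{g\mid gs=s'\}$. Following \cite{BL}, one puts $\bfK_R(S)=\bfK(\calh_R(S))$ and $\bfKH_R(S)=\bfKH(\calh_R(S))$.

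\begin{lemma}\label{lem:Hecke}
If $R$ is regular, then $\cald_{\calu_0}(S;R)$ is naturally equivalent to the category of perfect complexes of left $\calh_R(S)$-modules.
\end{lemma}

\begin{proof}
The objects $\ind_{s,U}R$ with $U\in\calu_0$ are projective and span a full subcategory which is opposite to $\calh_R(S)$. We have to see that they generate $\cald_{\calu_0}(S;R)$. An object of $\modR^U$ is a finitely generated $R[U/U']$-module for some open normal subgroup $U'$. This ring is regular, since $[U:U']$ is invertible in $R$. So the object has a finite resolution by summands of finite sums of copies of $\ind_{U'}^UR$.
\end{proof}

\section{Ordered $G$-spaces}\label{sec:ordered}

In Sections~\ref{sec:ordered} to~\ref{sec:elliptic} we fix a Noetherian ring $R$, a family $\calu$ and an invariant $\bfE$.

\subsection{Constructible sheaves}

A subset of a poset is a \emph{down-set} if it contains with each element all smaller ones. It is \emph{convex} if it contains with any two elements all elements between them. A \emph{profinite poset} is a cofiltered limit $K$ of finite posets, with the limit topology and order. With continuous monotone maps these form the pro-category of finite posets \cite{Speed}. Closed subsets of $K$ are again profinite posets. By compactness every closed down-set is an intersection of clopen down-sets. Put
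\[
\cala(K)=\colim_{K\to I}\Fun(I^{\mathrm{op}},\modR),
\]
where the colimit runs over the continuous monotone maps to finite posets. This is the category of constructible sheaves for the topology given by the open down-sets. It is abelian, exactness can be tested on the stalks $A(y)$ for $y\in K$, and $\cala$ takes cofiltered limits to colimits.

Let $C\subseteq K$ be clopen and convex. The points outside $C$ which lie below a point of $C$ form a closed down-set. It is contained in a clopen down-set $D$ disjoint from $C$, and $D\cup C$ is again a down-set. So $C$ is the preimage of a convex subset of $I$ for cofinally many maps $K\to I$. Hence extension by zero identifies $\cala(C)$ with the full subcategory of $\cala(K)$ of objects whose stalks vanish outside $C$.

\begin{definition}
An \emph{ordered space} is a td-space $Y$ with a partial order such that every compact subset lies in a compact open convex subset $K$ which is a profinite poset. We let $\cala(Y)$ be the union of the categories $\cala(K)$ under extension by zero. An \emph{ordered $G$-space} is an ordered space with a continuous order preserving $G$-action.
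\end{definition}

Each pair consisting of such a $K$ and a map $K\to I$ is fixed by an open subgroup of $G$. This provides germs and makes $\cala(Y)$ a smooth $G$-category. Pullback along a proper monotone $G$-map is a $G$-functor. We write $\Rep(S;Y)$, $\cald_\calu(S;Y)$ and $\Wh(Y)$ for the constructions of Section~\ref{sec:categories} applied to $\cala(Y)$. For the one point space we have $\cala(\mathrm{pt})=\modR$.

\begin{lemma}\label{lem:loc}
Let $Y'$ be a closed $G$-invariant down-set in an ordered $G$-space $Y$. Then $Y'$ and $Y\setminus Y'$ are ordered $G$-spaces, and there is a cofiber sequence
\[
\Wh(Y\setminus Y')\to\Wh(Y)\to\Wh(Y').
\]
\end{lemma}

\begin{proof}
Let $K\subseteq Y$ be compact, open and convex, and let $D$ run through the clopen down-sets of $K$ containing $K\cap Y'$. Their intersection is $K\cap Y'$. As $K$ and $D$ vary, the sets $K\cap Y'$ and $K\setminus D$ exhaust $Y'$ and $Y\setminus Y'$ by compact open convex subsets. This proves the first claim.

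The sequence $\cala(K\setminus D)\to\cala(K)\to\cala(D)$ is exact. Indeed, restriction to $D$ has extension by zero as a fully faithful left adjoint, and the projection of $A$ onto the extension by zero of $A|_{K\setminus D}$ verifies (AR). Taking the colimit over $D$ and then over $K$, we find that $\cala(Y\setminus Y')\to\cala(Y)\to\cala(Y')$ is exact. Now apply Lemma~\ref{lem:exact}.
\end{proof}

\subsection{Gradings}

A \emph{grading} of an ordered $G$-space $Y$ is a locally constant function $\nu\colon Y\to\IZ$ such that
\[
\nu(gy)-\nu(gy')=\nu(y)-\nu(y')>0\qquad\text{for all }y'<y\text{ and }g\in G.
\]
We do not require $\nu$ itself to be invariant. Let $Y^\delta$ be the $G$-space $Y$ with the trivial order, and let $\operatorname{res}\colon\cala(Y)\to\cala(Y^\delta)$ be the pullback.

\begin{lemma}\label{lem:graded}
If $Y$ has a grading, then there is a fully faithful $G$-functor $i\colon\cala(Y^\delta)\to\cala(Y)$ with $\operatorname{res}\circ i\cong\id$. For $U\in\COP$, every object of $\cala(Y)^U$ has a finite filtration with quotients in $i(\cala(Y^\delta)^U)$.
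\end{lemma}

\begin{proof}
Consider the full subcategory of $\cala(Y)$ of finite sums of objects supported on compact open antichains. It is $G$-invariant. The fibers of $\nu$ are clopen antichains, so this subcategory is $\bigoplus_m\cala(\nu^{-1}(m))$. Hence $\operatorname{res}$ maps it equivalently onto $\cala(Y^\delta)$, and we let $i$ be the inverse.

The function $y\mapsto\max_{u\in U}\nu(uy)$ is locally constant, strictly monotone and $U$-invariant. Its sublevel sets are clopen down-sets, and they define the required filtration.
\end{proof}

\section{The reduction to elliptic spaces}\label{sec:reduction}

From now on $G$ is as in Theorem~\ref{main}. Put $F=\prod_jF_j$, $V=\prod_jF_j^{n_j}$ and $\Gamma=\GL_F(V)$. The group $G$ acts on $\Gamma$-spaces through $\rho$. Let $\calo\subseteq F$ be the product of the valuation rings and $\varpi\in\calo$ be a tuple of uniformizers. For a finitely generated $F$-module $W$ we denote by $\dim W$ its length and by $W^*$ its dual. A \emph{lattice} in $W$ is a compact open $\calo$-submodule. We will use that the projection of a td-group onto its quotient by a closed subgroup has a continuous section.

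\begin{definition}\label{def:defect}
Consider a flag $0=V_0\subseteq V_1\subseteq\dots\subseteq V_k=V$ of $F$-submodules, a distinguished subquotient $W=V_j/V_{j-1}$, which may be zero, and a lattice in each of the other subquotients. Let $P\subseteq\Gamma$ be the stabilizer of the flag, and let $Q\subseteq P$ be the stabilizer of these lattices.

An ordered $G$-space $Y$ has \emph{defect $\le d$} if it has a grading and if, for some such data with $\dim W\le d$, there is a continuous $G$-map $Y\to\Gamma/Q$ whose composite with $\Gamma/Q\to\Gamma/P$ takes equal values at comparable points. We call $Y$ \emph{elliptic} if it has defect $\le0$.
\end{definition}

The one point space has defect $\le\dim V$. This section is devoted to the following result.

\begin{theorem}\label{the:reduction}
Let $c\in\IZ\cup\{-\infty\}$. Suppose that $\pi_n\Wh(Y)=0$ for all elliptic $Y$ and all $n>c$. Then $\pi_n\Wh(Y)=0$ for all $Y$ of defect $\le d$ and all $n>c+d$.
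\end{theorem}

We fix $Y$ of defect $\le d$, together with $W$, $P$, $Q$ and the map $Y\to\Gamma/Q$.

\subsection{The completed poset of lattices}

Let $\Lbar(W)$ be the set of all finitely generated $\calo$-submodules of $W$, ordered by inclusion. For a lattice $L$, the maps $M\mapsto M+\varpi^mL$ identify $\{M\mid M\subseteq L\}$ with the limit of the finite intervals $[\varpi^mL,L]$. We declare these profinite posets to be open in $\Lbar(W)$. This gives an ordered $\GL(W)$-space, in which lattices are isolated points by Nakayama's Lemma. Put
\[
X=\Lbar(W)\times\Lbar(W^*),
\]
with the product order and the diagonal action of $P$.

Let $T\subseteq X$ be the set of pairs of lattices. For $t=(L,L')\in T$ let $L''\subseteq W$ be the lattice dual to $L'$, and define $\vol(t)$ to be the relative length
\[
\operatorname{length}\bigl(L/(L\cap L'')\bigr)-\operatorname{length}\bigl(L''/(L\cap L'')\bigr).
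\]
The function $\vol$ is strictly monotone and \emph{$P$-invariant}. This invariance is the reason for including the factor $\Lbar(W^*)$. Put $T_m=\vol^{-1}(m)$. We write $T^\delta=\coprod_mT_m$ for $T$ with the trivial order.

The group $\GL(W)\times\GL(W^*)$ has finitely many orbits on $X$. The orbit of $(M,M')$ is determined by the ranks of $M$ and $M'$ over the factors of $\calo$. Enumerate the orbits as $O_0=\{(0,0)\},O_1,O_2,\dots$ so that $\dim FM+\dim FM'$ is non-decreasing. Over a single local field the submodules of rank $\le k$ of a lattice $L$ form a continuous image of the compact space $L^k$. It follows that each $O_0\cup\dots\cup O_j$ is a closed down-set. In particular the orbits are locally closed, so they carry the topology of a homogeneous space.

For an ordered $P$-space $X'$ put
\[
\Ybr{X'}=Y\times_{\Gamma/P}(\Gamma\times_PX').
\]
We order it componentwise in each fiber over $\Gamma/P$, points in different fibers being incomparable. A continuous section of $\Gamma\to\Gamma/P$ identifies $\Ybr{X'}$ with the product $Y\times X'$ of ordered spaces. So $\Ybr{X'}$ is an ordered $G$-space. Note that $\Ybr{O_0}=Y$.

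\begin{lemma}\label{lem:strata}
The space $\Ybr{T^\delta}$ is elliptic, and $\Ybr{O_j}$ has defect $\le d-1$ for $j\ge1$.
\end{lemma}

\begin{proof}
The homomorphism $Q\to\GL(W)$ is surjective. So the $\GL(W)$-orbit $O$ of an element $M$ of $\Lbar(W)$ or $\Lbar(W^*)$ is $Q/Q_M$, and there is a $G$-map
\[
\Ybr{O}\to\Gamma\times_QO=\Gamma/Q_M.
\]
If $M$ is a lattice in $W$, then $Q_M$ is the stabilizer of a flag with lattices in all subquotients. Since a grading $\nu$ of $Y$ pulls back to a grading of $\Ybr{T^\delta}$, the first claim follows.

Now write $O_j=O'\times O''$, where $O'$ and $O''$ are the orbits of $M$ and $M'$. If $M\ne0$, refine the flag by $FM\subseteq W$, use the lattice $M$ in $FM$, and distinguish $W/FM$. The stabilizer of these data is $Q_M$. If $M=0$, then $M'\neq0$. In this case refine the flag by the annihilator $W'\subsetneq W$ of $M'$, use the lattice dual to $M'$ in $W/W'$, and distinguish $W'$. The stabilizer is $Q_{M'}$. Comparable points of $O'$, or of $O''$, span the same $F$-module. So in both cases we get a map as in Definition~\ref{def:defect}, with a distinguished subquotient of smaller length.

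It remains to find a grading. Fix a lattice $L_0\subseteq V$. It induces a lattice in every subquotient of $V$ or $V^*$. A point of $\Gamma\times_PO'$ determines a subquotient of $V$ and a lattice in it. Let $\nu'$ be the length of this lattice relative to the induced one. The function $\nu'$ on the homogeneous space $\Gamma\times_PO'$ is invariant under the open stabilizer of $L_0$, so it is locally constant. Its difference at two comparable points is the length of the quotient of the two lattices, and this is $\Gamma$-invariant. Define $\nu''$ on $\Gamma\times_PO''$ in the same way. Then $\nu+\nu'+\nu''$ is a grading of $\Ybr{O_j}$.
\end{proof}

\subsection{The decomposition by volume}

\begin{lemma}\label{lem:volume}
There is an equivalence $\Wh(\Ybr{T^\delta})\simeq\Wh(\Ybr{X})$.
\end{lemma}

\begin{proof}
For statements which do not involve $G$ we identify $\Ybr{X}$ with $Y\times X$. An object of $\cala(Y\times X)$ is then a functor $A\colon T^{\mathrm{op}}\to\cala(Y)$ for which there are $t_-\le t_+$ in $T$ with the following two properties: $A(t)=0$ unless $t\le t_+$, and $A(t\vee t_-)\to A(t)$ is an isomorphism for all $t$. Here $\vee$ is the componentwise sum of lattices. We say that $A$ has \emph{level} $(t_-,t_+)$. The objects of a given level are closed under kernels and cokernels.

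Only finitely many elements of $T_m$ lie below a given $t_+$, because the residue fields are finite. So restriction defines a $G$-functor
\[
\Psi_m\colon\cala(\Ybr{X})\to\cala(\Ybr{T_m})=\bigoplus_{t\in T_m}\cala(Y).
\]
It has the exact left adjoint $\Phi_m$ given by
\[
(\Phi_mB)(t')=\bigoplus_{t\in T_m,\;t\ge t'}B_t.
\]
As the adjoint of an equivariant functor, $\Phi_m$ is equivariant. It preserves germs, since each unit $B\to\Psi_m\Phi_mB$ is equivariant for an open subgroup. As $\vol$ is strictly monotone, the unit is an isomorphism and $\Psi_{m'}\Phi_m=0$ for $m'>m$.

Exact adjoint $G$-functors induce adjoint functors on $\Rep(S;-)$ and on $\cald_\calu(S;-)$. So the functors $\Phi_m$ embed the categories $\cald_\calu(S;\Ybr{T_m})$ fully faithfully into $\cald_\calu(S;\Ybr{X})$, and all morphisms from the image of $\Phi_{m'}$ to the image of $\Phi_m$ vanish for $m'>m$.

We show that these images generate. Let $A\in\cala(\Ybr{X})^U$ be non-zero, with underlying object of level $(t_-,t_+)$. Let $m$ be maximal with $\Psi_mA\ne0$. If $t\in T_m$ and $A(t)\ne0$, then $A(t\vee t_-)\neq0$, so $t\ge t_-$ by maximality. Hence $m\ge\vol(t_-)$, and $\Phi_m\Psi_mA$ has level $(t_-,t_+)$. The kernel and the cokernel of the counit $\Phi_m\Psi_mA\to A$ are therefore $U$-equivariant objects of the same level. They are annihilated by $\Psi_{m'}$ for all $m'\ge m$. By induction on $m$, the object $\ind_{s,U}A$ lies in the stable subcategory generated by the images of the functors $\Phi_{m'}$.

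We have obtained a semiorthogonal decomposition of $\cald_\calu(S;\Ybr{X})$ indexed by $\IZ$. Since $\bfE$ is an invariant, the $G$-functor $\bigoplus_m\Phi_m\colon\cala(\Ybr{T^\delta})\to\cala(\Ybr{X})$ induces an equivalence on $\bfE(\cald_\calu(S;-))$ for every $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:reduction}]
We use induction on $d$, the case $d=0$ being the hypothesis. Lemma~\ref{lem:loc} gives a cofiber sequence
\[
\Wh(\Ybr{X\setminus O_0})\to\Wh(\Ybr{X})\to\Wh(Y).
\]
It also shows that the first term is a finite iterated extension of the spectra $\Wh(\Ybr{O_j})$ for $j\ge1$. By Lemma~\ref{lem:strata} and the induction hypothesis, the homotopy groups of the first term vanish in degrees $>c+d-1$. By Lemmas~\ref{lem:strata} and~\ref{lem:volume}, those of the second term vanish in degrees $>c$. So those of the third vanish in degrees $>c+d$.
\end{proof}

\section{The elliptic case}\label{sec:elliptic}

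\begin{theorem}\label{the:elliptic}
Let $Y$ be an elliptic ordered $G$-space.
\begin{enumerate}
\item\label{ell:K} If $\bfE=\bfK$ and $\calu=\COP$, then $\pi_n\Wh(Y)=0$ for $n>\dim V+1$;
\item\label{ell:KH} If $\bfE$ is homotopy invariant, then $\Wh(Y)\simeq0$.
\end{enumerate}
\end{theorem}

We first treat the trivial order.

\begin{lemma}\label{lem:trivial}
If $Y$ is elliptic, then $\Wh(Y^\delta)\simeq0$ for all $\bfE$ and $\calu$. Moreover, $\cald(S;Y^\delta)$ is closed under the standard truncation functors of $D^b(\Rep(S;Y^\delta))$.
\end{lemma}

\begin{proof}
We have a $G$-map $Y\to\Gamma/Q$, where $Q$ is the stabilizer of a flag $(V_j)$ and of lattices $L_j\subseteq V_j/V_{j-1}$ for all $j$. Split the flag and put $L^{(m)}=\bigoplus_j\varpi^{jm}L_j$. Let $\Gamma_m\subseteq\Gamma$ be the stabilizer of $L^{(m)}$, and put $Q_m=Q\cap\Gamma_m$. A block triangular matrix $(q_{ab})\in Q$ lies in $Q_m$ if and only if $\varpi^{(b-a)m}q_{ab}L_b\subseteq L_a$ for all $a<b$. So $Q$ is the increasing union of the open subgroups $Q_m$.

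Put $Y_m=Y^\delta\times_{\Gamma/Q}\Gamma/Q_m$, with the trivial order. A section of $\Gamma\to\Gamma/Q$ identifies $Y_m$ with the product of $Y^\delta$ and the discrete set $Q/Q_m$. Thus $\cala(Y_m)=\bigoplus_{Q/Q_m}\cala(Y^\delta)$. Summation over the fibers defines $G$-functors $\cala(Y_m)\to\cala(Y_{m+1})\to\cala(Y^\delta)$. Since $\colim_mQ/Q_m$ is a point, we get $\cala(Y^\delta)=\colim_m\cala(Y_m)$. These functors are exact, so they commute with truncations. By Lemma~\ref{lem:exact}~\ref{lem:exact:colim} it suffices to prove both claims for $Y_m$.

The space $Y_m$ maps to the smooth $G$-set $Z=\Gamma/\Gamma_m$, whose isotropy groups are compact because $\rho$ is proper. Let $Y_{m,\xi}$ be the fiber over $\xi\in Z$. Decomposing sheaves along these fibers gives a natural section of $\cald_\calu(S\times Z;Y_m)\to\cald_\calu(S;Y_m)$. So $\Wh(Y_m)\simeq0$ by Lemma~\ref{lem:retract}. By Lemma~\ref{lem:compact}, the same decomposition identifies $\Rep(S;Y_m)$ with the product of the categories $\Ind(\cala(Y_{m,\xi})^{G_s\cap G_\xi})$, where $(s,\xi)$ runs through representatives of the orbits in $S\times Z$. It identifies $\cald(S;Y_m)$ with the direct sum of the categories $D^b(\cala(Y_{m,\xi})^{G_s\cap G_\xi})$, and this is closed under truncations.
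\end{proof}

We use the theorem of the heart and d\'evissage in the following combined form.

\begin{theorem}[{Burklund-Levy \cite[Theorem~1.3]{BurklundLevy}}]\label{the:devissage}
Let $\calc\to\calc'$ be an exact functor of small idempotent complete stable $\infty$-categories whose image generates $\calc'$. Suppose that $\calc$ has a bounded $t$-structure and that the functor is fully faithful on its heart. Then $K_n(\calc)\to K_n(\calc')$ is bijective for $n\ge0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{the:elliptic}]
\ref{ell:K} By Lemma~\ref{lem:trivial} the category $\cald(S;Y^\delta)$ has a bounded $t$-structure whose heart is a full subcategory of $\Rep(S;Y^\delta)$. By Lemma~\ref{lem:graded} the functor $i$ is fully faithful on $\Rep(S;Y^\delta)$, and the image of $\cald(S;Y^\delta)$ generates $\cald(S;Y)$. Let $\bfF(S)$ be the cofiber of $\bfK(\cald(S;Y^\delta))\to\bfK(\cald(S;Y))$. Theorem~\ref{the:devissage} gives $\pi_n\bfF(S)=0$ for $n\ge1$.

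The product of the extended Bruhat-Tits buildings of the groups $\GL_{n_j}(F_j)$ is, after subdivision, a model for $\EG$ of dimension $\dim V$, see \cite[Theorem~4.13]{Lueck-survey}. Hence $H_n^G(\EG;\bfF)=0$ for $n>\dim V$, and $\pi_n\Wh(\bfF)=0$ for $n>\dim V+1$. Finally $\Wh(Y)\simeq\Wh(\bfF)$ by Lemma~\ref{lem:trivial}.

\ref{ell:KH} We adapt the usual homotopy for graded rings. Let $\nu$ be a grading. For $A\in\cala(Y)$ let $A_{\le j}$ be the subobject given by the clopen down-set $\{\nu\le j\}$, and put
\[
\Rees(A)=\bigoplus_{j\in\IZ}A_{\le j}\,z^j\subseteq A\otimes\IZ[z^{\pm1}].
\]
This is an exact functor to $\IZ[z]$-modules in $\Ind(\cala(Y))$. For $g\in G$ the function $c_g=\nu-\nu\circ g^{-1}$ is locally constant and takes equal values at comparable points. So multiplication by $z^{c_g}$ is a natural isomorphism $g\Rees(A)\cong\Rees(gA)$, and these isomorphisms make $\Rees$ equivariant. On a given compact subset of $Y$ we have $c_g=0$ for all $g$ in an open subgroup. Hence $\Rees$ induces an exact functor from $\Rep(S;Y)$ to $\IZ[z]$-modules in $\Rep(S;Y)$.

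If $A$ is in the image of $i$, multiplication by $z^{-\nu}$ gives an equivariant isomorphism $\Rees(A)\cong A\otimes\IZ[z]$. By Lemmas~\ref{lem:graded} and~\ref{lem:poly} we therefore obtain a functor
\[
\Rees\colon\cald_\calu(S;Y)\to\cald_\calu(S;Y)\otimes\IZ[z].
\]
The endomorphisms $z-1$ and $z$ of $\Rees(A)$ are injective, with cokernels $A$ and $i(\operatorname{res}A)$. So this functor specializes to $\id$ at $z=1$ and to $i\circ\operatorname{res}$ at $z=0$. By homotopy invariance $\bfE(i)$ is an equivalence with inverse $\bfE(\operatorname{res})$. Thus $\Wh(Y)\simeq\Wh(Y^\delta)\simeq0$.
\end{proof}

\section{The condition on centralizers}\label{sec:cent}

In this section we assume that $\calh(G;R)$ is defined. We call a prime \emph{bad} if it is not invertible in $R$. Every $U\in\COP$ has an open normal subgroup in $\calu_0$. So for bad $\ell$ the Sylow $\ell$-subgroups of $U$ are finite, and they are trivial for almost all bad $\ell$. They are all trivial if and only if $U\in\calu_0$.

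\subsection{Sufficiency}

\begin{theorem}\label{the:Green}
If $R$ is Noetherian and (Cent) holds, then the map
$\Wh\bigl(\bfK(\cald_{\calu_0}(-;R))\bigr)\to\Wh(\bfK'_R)$ is an equivalence.
\end{theorem}

\begin{proof}
The argument is modeled on the Green correspondence. Let $\calf$ be a set of finite subgroups of $G$ whose orders are $1$ or powers of bad primes. Suppose that $\calf$ is non-empty, is closed under conjugation and passing to subgroups, and consists of finitely many conjugacy classes. Let $\calu(\calf)$ be the family of those $U\in\COP$ whose Sylow subgroups for bad primes lie in $\calf$. Then $\calu(\{1\})=\calu_0$, and $\COP$ is the directed union of the families $\calu(\calf)$. So it suffices to add one conjugacy class at a time.

Let $\Pi\ne1$ be maximal in $\calf$, of order a power of $\ell$, and let $\calf'$ be obtained from $\calf$ by removing the conjugates of $\Pi$. Put
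\[
\calq(S)=\cald_{\calu(\calf)}(S;R)/\cald_{\calu(\calf')}(S;R).
\]
We have to show $\Wh(\bfK\circ\calq)\simeq0$. By maximality, a conjugate of $\Pi$ contained in some $U\in\calu(\calf)$ is a Sylow subgroup of $U$.

By (Cent) the centralizer of $\Pi$ is compact, and hence so is the normalizer $N_G\Pi$. Choose a compact open subgroup $H\supseteq N_G\Pi$. Let $\calq_H(S)\subseteq\calq(S\times G/H)$ be the thick subcategory generated by the objects $\ind_{(s,H),U}A$ with $U\in\calu(\calf)$ and $\Pi\subseteq U\subseteq G_s\cap H$. By Lemma~\ref{lem:retract} it is enough to show that the projection $\calq_H(S)\to\calq(S)$ is an equivalence up to idempotent completion.

To prove that it is fully faithful, apply Lemma~\ref{lem:Mackey} to two generators, induced from $U$ and $U'$. The Mackey sum for $S\times G/H$ is the part of the sum for $S$ indexed by the double cosets in $H$. The summand of $g$ vanishes unless $U\cap gU'g^{-1}$ contains a conjugate $\Pi_1$ of $\Pi$. In that case Sylow's Theorem gives $u\in U$ and $u'\in U'$ with $\Pi_1=u\Pi u^{-1}$ and $g^{-1}\Pi_1g=u'\Pi u'^{-1}$. Then $u^{-1}gu'\in N_G\Pi$, so $g\in H$. Thus the two sums agree.

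It remains to see that the image generates. A generator $\ind_{s,U}A$ is zero in $\calq(S)$ unless $U$ contains a conjugate of $\Pi$. After conjugating $(s,U,A)$ we may assume $\Pi\subseteq U$. Then $[U:U\cap H]$ is prime to $\ell$. For each bad prime $\ell'$ dividing this index, let $U_{\ell'}$ be the product of a Sylow $\ell'$-subgroup of $U$ and an open normal subgroup of $U$ in $\calu_0$. It lies in $\calu(\calf')$ and has index prime to $\ell'$. The greatest common divisor of the indices of $U\cap H$ and the $U_{\ell'}$ is invertible in $R$. So $A$ is a retract of $\ind_{U\cap H}^UA\oplus\bigoplus_{\ell'}\ind_{U_{\ell'}}^UA$. Hence $\ind_{s,U}A$ is a retract of $\ind_{s,U\cap H}A$ in $\calq(S)$.
\end{proof}

\subsection{Necessity}

\begin{theorem}\label{the:sharp}
Let $G$ be a connected reductive $p$-adic group and $R$ be commutative. If (Cent) fails, then \eqref{assembly} is not surjective for $n=2$.
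\end{theorem}

\begin{proof}
We evaluate a higher orbital integral, in the spirit of Blanc-Brylinski \cite{BB}, on a Dennis-Stein symbol. Let $y\in G$ have bad prime order $\ell$ and non-compact centralizer. Then $G$ has an infinite open pro-$p$ subgroup, so $p$ is invertible in $R$ and $\ell\ne p$. Choose a homomorphism from $R$ to a field $k$ of characteristic $\ell$. By naturality it suffices to find an element of $K_2(\calh(G;\IZ[1/p]))$ whose image in $K_2(\calh(G;k))$ is not in the image of the assembly map. We normalize Haar measures so that open pro-$p$ subgroups have volume a power of $p$.

\emph{Step 1: A torus.} The element $y$ is semisimple. The identity component of its algebraic centralizer is reductive and contains $y$ in its center. Its group of rational points is not compact, so it is isotropic \cite{Prasad}. Hence $y$ lies in the group $T$ of rational points of a maximal torus which admits a continuous epimorphism $\lambda\colon T\to\IZ$. Let $\lambda_1\colon T\to\IF_\ell$ be the reduction of $\lambda$. The $\ell$-power torsion subgroup of $T$ is finite and non-trivial. Let $x$ be an element of maximal order in it, and put $C=\langle x\rangle$. Then $x$ does not lie in the open subgroup of $\ell$-th powers. So there is a continuous homomorphism $\lambda_2\colon T\to\IF_\ell$ with $\lambda_2(x)=1$.

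The open set $\lambda^{-1}(1)$ is Zariski dense in the torus. So it contains an element $t$ whose centralizer is the torus and which satisfies $w(t)\ne ct$ for all $w$ in the absolute Weyl group and all $c\in C\setminus\{1\}$. The conjugacy class $(t)$ is closed in $G$ and homeomorphic to $G/T$. It contains no $ct$ with $c\in C\setminus\{1\}$. Since $\lambda(t)=1$, it meets no compact subgroup.

Choose an open pro-$p$ subgroup $U$, normalized by $x$, so small that the set $\Omega_0=\{utu^{-1}\mid u\in U\}$ satisfies $c\Omega_0\cap(t)=\emptyset$ for $c\in C\setminus\{1\}$. As $\Omega_0$ is compact and open in $(t)$, there is a compact open subset $\Omega\subseteq G$ with
\[
\Omega\cap(t)=\Omega_0,\qquad x\Omega x^{-1}=\Omega,\qquad c\Omega\cap(t)=\emptyset\quad\text{for }c\in C\setminus\{1\}.
\]
Let $f$ be the characteristic function of $\Omega$. Choose an open subgroup $U'\subseteq U$, normalized by $x$, under which $f$ is bi-invariant. Put $e=e_{U'}$.

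\emph{Step 2: A cocycle.} Consider the locally constant kernels $\kappa\colon G\times G\to k$ which satisfy $\kappa(gs,hs)=\kappa(g,h)$ for $s\in T$ and vanish for $gh^{-1}$ outside a compact set. They form an algebra under composition of kernels. It contains $\calh(G;k)$, a function $a$ being identified with the kernel $a(gh^{-1})$. The formula
\[
\Tr(\kappa)=\int_{G/T}\kappa(gt,g)\,dg
\]
defines a trace. Indeed, the integrand has compact support because $G/T\cong(t)$ is closed in $G$, and the trace property follows from the substitution $(g,h)\mapsto(gt,h)$ on $(G\times G)/T$.

The homomorphisms $\lambda_1$ and $\lambda_2$ vanish on the pro-$p$ group $U\cap T$. So there are locally constant functions $\beta_1,\beta_2\colon G\to\IF_\ell$ with $\beta_j|_U=0$ and $\beta_j(gs)=\beta_j(g)+\lambda_j(s)$ for $s\in T$. They define derivations $(\partial_j\kappa)(g,h)=(\beta_j(g)-\beta_j(h))\kappa(g,h)$. Therefore
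\[
\tau(a_0\otimes a_1\otimes a_2)=\Tr(a_0\cdot\partial_1a_1\cdot\partial_2a_2)
\]
is a Hochschild $2$-cocycle on $\calh(G;k)$. It vanishes whenever the product of the supports of $a_0$, $a_1$ and $a_2$ misses $(t)$.

For $H\in\COP$, this product lies in a conjugate of $H$ for every generator of the cyclic bar complex of $\calh_k(G/H)$. So $\tau$ pulls back to the zero cochain on each of these complexes, hence on their colimit over the orbit category. Consequently $\tau$ annihilates the image of the assembly map in Hochschild homology. The Dennis trace $\operatorname{dtr}$ is a natural transformation on non-connective $K$-theory, so it commutes with assembly maps. Thus $\tau\circ\operatorname{dtr}$ vanishes on the image of $H_2^G(\EG;\bfK_k)$.

\emph{Step 3: A symbol.} If $a$ and $b$ are elements of a commutative ring and $1-ab$ is a unit, there is a natural element $\langle a,b\rangle$ in $K_2$. It equals $\{a,1-ab\}$ if $a$ is a unit \cite[III.5.11]{Weibel-book}. Its Dennis trace is the Hochschild class of $\pm(1-ab)^{-1}da\wedge db$. It suffices to check this in the smooth ring $\IZ[a,b,(1-ab)^{-1}]$. There one may invert $a$, and the formula follows from the one for Steinberg symbols.

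In $\IZ[C][z]$ put $N=\sum_{c\in C}c$, $a=(1-x)z$ and $b=N$. Then $ab=0$. Differentiating $(1-x)N=0$ gives $(1-x)\,dN=N\,dx$, so $da\wedge db=N\,dz\wedge dx$. Let $\xi$ be the image of $\langle a,b\rangle$ under the ring homomorphism
\[
\IZ[C][z]\to e\calh(G;\IZ[1/p])e,\qquad x\mapsto xe,\quad z\mapsto f.
\]
Then $\pm\operatorname{dtr}(\xi)$ is represented by the cycle
\[
\sum_{c\in C}\bigl(ce\otimes f\otimes xe-ce\otimes xe\otimes f\bigr).
\]
For the summand of $c$ the product of the supports is $cx\Omega$. So only $c=x^{-1}$ contributes to the value of $\tau$. Explicitly, $\tau(a_0\otimes a_1\otimes a_2)$ is the integral of
\[
a_0(gth_1^{-1})\,a_1(h_1h_2^{-1})\,a_2(h_2g^{-1})\,\bigl(\beta_1(h_1)-\beta_1(h_2)\bigr)\bigl(\beta_2(h_2)-\beta_2(g)\bigr)
\]
over $h_1,h_2\in G$ and $gT\in G/T$. For both remaining terms the integrand vanishes unless $gtg^{-1}\in\Omega$. So we may take $g\in U$, and then $h_1\in Uxt$.

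For $x^{-1}e\otimes xe\otimes f$ we get $h_2\in Ut$, so $\beta_1(h_1)-\beta_1(h_2)=\lambda_1(x)=0$. For $x^{-1}e\otimes f\otimes xe$ we get $h_2\in Ux$, so the product of the last two factors is $\lambda_1(t)\lambda_2(x)=1$. Hence
\[
\pm\tau(\operatorname{dtr}(\xi))=\int_{G/T}f(gtg^{-1})\,dg.
\]
This is the volume of $UT/T$. It is a power of $p$ and therefore non-zero in $k$.
\end{proof}

\section{Proof of the Main Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}]
\ref{main:G} Apply Theorems~\ref{the:reduction} and~\ref{the:elliptic}~\ref{ell:K} to the one point space. This gives
\begin{equation}\label{bound}
\pi_n\Wh(\bfK'_R)=0\qquad\text{for }n>2\dim V+1
\end{equation}
for \emph{every} Noetherian ring $R$. By the Bass-Heller-Swan decomposition for stable $\infty$-categories \cite{Saunier}, the spectrum $\Sigma\bfK(\calc)$ is a natural retract of $\bfK(\calc\otimes\IZ[z^{\pm1}])$. With Lemma~\ref{lem:poly} we conclude that $\pi_n\Wh(\bfK'_R)$ is a direct summand of $\pi_{n+j}\Wh(\bfK'_{R[\IZ^j]})$ for all $j\ge0$. The ring $R[\IZ^j]$ is Noetherian, so the latter group vanishes for large $j$ by \eqref{bound}. Thus $\Wh(\bfK'_R)\simeq0$, which is the bijectivity of the assembly map.

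For $U\in\COP$ the abelian category $\modR^U$ is Noetherian. Hence $K'_n(U;R)=0$ for $n\le-1$ by \cite[Theorem~7]{Schlichting}. The self-map of $G/U$ given by an element centralizing $U$ induces the identity functor on $\modR^U$, up to isomorphism. For any smooth $G$-homology theory with these two properties, the results of \cite[Section~2]{recipes} give the first quadrant spectral sequence converging to the homology of $\EG$, identify this homology in degree $0$ with the colimit over $\Sub_\cali(G)$, and show that it vanishes in negative degrees.

\ref{main:K} Lemma~\ref{lem:Hecke} gives $\bfK_R\simeq\bfK(\cald_{\calu_0}(-;R))$. So the first claim follows from \ref{main:G} and Theorem~\ref{the:Green}. If the orders of all finite subgroups are invertible in $R$, then $\calu_0=\COP$ by the beginning of Section~\ref{sec:cent}, and therefore $\bfK_R\simeq\bfK'_R$.

\ref{main:sharp} This is Theorem~\ref{the:sharp}.

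\ref{main:KH} Let $\Lambda\subseteq\IQ$ be obtained from $\IZ$ by inverting the primes which are invertible in $R$. The family $\calu_0$ is the same for $\Lambda$ and $R$. The morphism groups of $\calh_\Lambda(S)$ are torsion free, and $\calh_\Lambda(S)\otimes R=\calh_R(S)$. Since $\Lambda$ is regular, Lemma~\ref{lem:Hecke} gives
\[
\bfKH_R(S)\simeq\bfKH\bigl(\cald_{\calu_0}(S;\Lambda)\otimes R\bigr).
\]
Now apply Theorems~\ref{the:reduction} and~\ref{the:elliptic}~\ref{ell:KH} with the ring $\Lambda$, the family $\calu_0$, the invariant $\bfKH(-\otimes R)$, and $c=-\infty$.
\end{proof}

\section{Examples}

Here $F$ is a single non-Archimedean local field with residue field $\IF_q$ of characteristic $p$.

\begin{example}[$\GL_n(F)$ and $\SL_n(F)$]
Let $R$ be a commutative regular $\IZ[1/p]$-algebra. For a prime $\ell\ne p$, the group $\GL_n(F)$ has an element of order $\ell$ if and only if $\ell$ divides $|\GL_n(\IF_q)|$. Its center is not compact. So for $\GL_n(F)$ the map \eqref{assembly} is bijective in all degrees if and only if $|\GL_n(\IF_q)|$ is invertible in $R$.

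For $n\ge2$, an element of order $\ell\neq p$ in $\SL_n(F)$ has a compact centralizer if and only if it acts irreducibly on $F^n$. A reducible one exists if and only if $\GL_{n-1}(F)$ has an element of order $\ell$. So for $\SL_n(F)$ the criterion is that $|\GL_{n-1}(\IF_q)|$ is invertible in $R$.
\end{example}

\begin{example}[Finitely generated representations]\label{ex:fg}
Suppose that subrepresentations of finitely generated smooth $G$-representations over $R$ are finitely generated. By \cite{Dat,DHKM} this holds if $G$ is connected reductive and $R$ is a commutative Noetherian $\IZ[1/p]$-algebra. We claim that $\cald(G/G;R)$ is then the bounded derived category of finitely generated smooth representations.

Let $M$ be such a representation, and choose a finite-dimensional model for $\EG$. The cellular chain complex gives a finite resolution $C_*(\EG)\otimes M$ of $M$ by sums of representations $\ind_U^G(M|_U)$. It is a directed union of subcomplexes whose terms are finite sums of generators of $\cald(G/G;R)$. Since $\hom^*(M,-)$ commutes with filtered colimits of representations, $M$ is a retract of one of these subcomplexes in the derived category. This proves the claim.

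So Theorem~\ref{main}~\ref{main:G} identifies the Grothendieck group of finitely generated smooth $G$-representations with the colimit of the corresponding groups of the compact open subgroups. This applies to all fields of characteristic $\ell\ne p$, whether or not (Cent) holds.
\end{example}

\begin{example}[Characteristic $p$]
Let $G$ be a connected reductive group over $F$ and $k$ be a field of characteristic $p$. A compact open subgroup has only finitely many irreducible smooth representations over $k$, because an open normal pro-$p$ subgroup acts trivially on them. The action of $G$ on its extended building is cocompact. Hence $K'_0(G;k)$ is finitely generated. If $k$ is finite, then d\'evissage, Quillen's computation for finite fields and the spectral sequence show that every $K'_n(G;k)$ is finitely generated, and is finite once $n$ exceeds the dimension of the extended building.

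Take $G=\SL_2(\IQ_p)$ with $p$ odd, and $k=\IF_p$. The two vertex stabilizers have the irreducible representations $\sigma_a$ and $\sigma'_a$ for $0\le a\le p-1$, given by symmetric powers. Inducing the characters of the Iwahori subgroup yields the relations $\sigma_a+\sigma_{p-1-a}=\sigma'_a+\sigma'_{p-1-a}$ for $0\le a\le(p-1)/2$. Therefore
\[
K'_0(\SL_2(\IQ_p);\IF_p)\cong\IZ^{(3p-1)/2}\oplus\IZ/2.
\]
\end{example}

\section{Allowing unions of open subgroups}

Assertions \ref{main:G}, \ref{main:K} and \ref{main:KH} of Theorem~\ref{main} remain true if $G$ is only an increasing union of open subgroups $G_j$ each of which admits a homomorphism $\rho$ as in the theorem. Indeed, for $\bfF=\bfE(\cald_\calu(-;R))$ Lemma~\ref{lem:Mackey} shows that $\bfF$ is the homotopy colimit of the functors $\bfF(-\times G/G_j)$, and $\Wh(\bfF(-\times G/G_j))$ is the cofiber of the assembly map for $G_j$. This covers all closed subgroups of $\GL_n$ over the finite adeles of a global field.

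\end{document}
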